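\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Polynomials factoring under substitutions:\\ A Ritt--Gourin theorem for arbitrary rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F\in\C[x_1,\ldots,x_n]$ be an irreducible polynomial that involves all of its $n\ge2$ variables. We prove that the number of irreducible factors of $F(f_1(t_1),\ldots,f_n(t_n))$ is bounded in terms of the degree of $F$ alone, for all nonconstant rational functions $f_i$, unless $F=0$ is an addition law for trigonometric or elliptic functions. The exceptions are determined exactly. For $n\ge3$ and non-exceptional $F$, all factorizations come from finitely many substitutions. Ritt and Gourin proved such statements for the substitutions $f_i(t)=t^{m_i}$.

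As a consequence, we obtain a finite test for hereditary irreducibility, valid for every polynomial in three or more variables.
\end{abstract}

\section{Introduction}\label{sec:intro}

In 1927, Ritt \cite{Ri} studied how an irreducible polynomial $F\in\C[x_1,\ldots,x_n]$ factors when its variables are replaced by powers. His result, in the form given to it by Gourin \cite{Go}, says that if $F$ has at least three terms, then all factorizations of the polynomials $F(t_1^{m_1},\ldots,t_n^{m_n})$ are induced by finitely many of them. In particular, the number of factors is bounded independently of the exponents.

The general problem is to describe the factorizations of
\begin{equation}\label{eq:subst}
F\big(f_1(t_1),\ldots,f_n(t_n)\big)
\end{equation}
for arbitrary polynomials or rational functions $f_i$; see Schinzel \cite{Sc00} for its history. It has mostly been studied for particular $F$. The case $F=x_1-x_2$ is the problem of Davenport, Lewis, and Schinzel \cite{DLS}, and there the number of factors is unbounded. For $F=x_1+x_2+x_3$, Ehrenfeucht and Pe\l czy\'nski showed that \eqref{eq:subst} is irreducible for all nonconstant polynomials $f_i$ (see \cite{Sc00}). Schinzel \cite{Sc85} and Fried \cite{Fr87} extended this to rational functions. To our knowledge, it was not known which $F$ have a bounded number of factors, nor how to recognize those that always stay irreducible.

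\paragraph{Our results.}
Throughout, $F\in\C[x_1,\ldots,x_n]$ is irreducible, involves every variable, and has degree at most $d$ in each variable. For a tuple $f=(f_1,\ldots,f_n)$ of nonconstant rational functions, $\nu(F;f)$ denotes the number of irreducible factors of the numerator of \eqref{eq:subst}. We write $C(d)$ for computable constants that depend on $d$ only.

\begin{theorem}[{\bf Number of factors}]\label{thm:number}
Let $n\ge2$. Then $F$ has exactly one of the following properties.\\
$(i)$ For every tuple $f$ of nonconstant rational functions, $\nu(F;f)\le C(d)$.\\
$(ii)$ There are nonconstant meromorphic functions $r_1,\ldots,r_n$ on $\C$ such that
\[
F\big(r_1(s_1),\ldots,r_n(s_n)\big)=0\quad\text{identically on the hyperplane}\quad s_1+\cdots+s_n=0.
\]
Moreover, either every $r_i$ is a rational function of $e^s$, or the $r_i$ are elliptic functions for a common lattice, each of which is invariant under some rotation $s\mapsto\zeta_is+\tau_i$ with $\zeta_i\ne1$.
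\end{theorem}

Let us check at once that $\nu(F;f)$ is unbounded in case $(ii)$. If $r_i(s)=R_i(e^s)$, take $f_i(t)=R_i(t^m)$. Then $t_1\cdots t_n-\zeta$ is a factor of \eqref{eq:subst} for every $m$th root of unity $\zeta$.

In the elliptic case, let $\Lambda$ be the common lattice and $\Lambda_i$ the full period lattice of $r_i$, and choose an integer $k\ge1$ with $k\Lambda_i\subset\Lambda$ for all $i$. We have $\zeta_i\Lambda_i=\Lambda_i$, so the $i$th rotation has order at most $6$ and acts on $E_i=\C/mk\Lambda_i$. The quotient is $\PP^1$, and $r_i$ descends to a rational function $f_i$ on it. For $\tau\in\Lambda$, the hyperplane $\sum s_i=\tau$ maps onto a component of a fiber of the sum map $\prod E_i\to\C/m\Lambda$. This gives at least $m^2$ distinct hypersurfaces in $\prod E_i$, and \eqref{eq:subst} vanishes on their images in $(\PP^1)^n$. Hence $\nu(F;f)\ge m^2/6^n$.

With three or more variables we can also say where the factors come from. If $f_i=g_i\circ h_i$ for all $i$, then the equality $\nu(F;f)=\nu(F;g)$ means that the factors produced by $g$ stay irreducible under the further substitution $h$.

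\begin{theorem}[{\bf Origin of the factors}]\label{thm:origin}
Let $n\ge3$. There are sets $A_1,\ldots,A_n\subset\PP^1$, each of size at most $4d^2+1$, such that every tuple $f$ has decompositions $f_i=b_i\circ e_i\circ h_i$ with the following properties.\\
$(a)$ $\nu(F;f)=\nu(F;b\circ e)$.\\
$(b)$ All branch values of $b_i\circ e_i$ lie in $A_i$.\\
$(c)$ $\deg b_i\le C(d)$, and the Galois closure of $e_i$ has genus at most $1$.\\
If $F$ does not have property $(ii)$, then every $e_i$ can be taken to be the identity.
\end{theorem}

Up to a M\"obius change of its variable, there are only finitely many rational functions with bounded degree and prescribed branch values. So, outside case $(ii)$, finitely many substitutions account for all factorizations, as in the theorem of Ritt and Gourin. The functions $e_i$ of large degree are classical: they are power maps, Chebyshev polynomials, dihedral quotient maps, and maps induced by isogenies of elliptic curves.

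\paragraph{Discussion.}
The alternative in Theorem \ref{thm:number}, between a bound and a hidden group law, has the same shape as the theorem of Elekes and Szab\'o \cite{ES} on zeros in Cartesian products. Here the exceptional class is smaller. The Cayley cubic $x^2+y^2+z^2-2xyz-1$ belongs to it, with $r_i=\cosh$, but $x+y+z$ does not. Neither does $(x^3-x)yz-1$, because $r_1$ would have to omit the values $0$ and $\pm1$.

The proof views the factors as orbits of a subgroup of a product of fundamental groups. We use a familiar commutator argument for subgroups of direct products (see \cite{BHMS}). Llosa Isenrich \cite{Ll} applied this circle of ideas to smooth hypersurfaces in products of compact Riemann surfaces, where maps to an elliptic curve are the exception. His result is the closest topological precedent for ours. Our setting has two further difficulties: the branch values of the $f_i$ are unrestricted, and an exact answer must use the fact that the covers have genus zero. For the latter we use a fixed-point estimate of Guralnick and Thompson \cite{GT}. Lemma \ref{lem:translates} belongs to the study of pullbacks by isogenies, for which see Zannier \cite{Za}. For two variables we use a reduction due to Fried \cite{Fr73}, followed by a genus estimate in the manner of Pakovich \cite{Pa}.

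Two limitations should be noted. Our constants $C(d)$ are very large for $n\ge3$. For $n=2$ we bound the number of factors, but we do not describe all reducible substitutions.

\paragraph{Applications.}
The polynomial $F$ is \emph{hereditarily irreducible} if \eqref{eq:subst} is irreducible for all nonconstant polynomials $f_i$. This property was studied by Abhyankar and Rubel \cite{AR} and by Rubel, Schinzel, and Tverberg \cite{RST}. Its definition involves substitutions of every degree. We show that bounded degrees suffice, whether or not $F$ is exceptional.

\begin{theorem}[{\bf Hereditary irreducibility}]\label{thm:hip}
Let $n\ge3$. If \eqref{eq:subst} is irreducible for all nonconstant polynomials $f_i$ of degree at most $C(d)$, then $F$ is hereditarily irreducible. The same holds with rational functions in place of polynomials, in both hypothesis and conclusion.
\end{theorem}

\paragraph{Organization.}
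Section \ref{sec:main} derives Theorem \ref{thm:origin}, and Theorem \ref{thm:number} for $n\ge3$, from two propositions. These are established in Sections \ref{sec:key} and \ref{sec:genus}. Section \ref{sec:two} treats $n=2$, and Section \ref{sec:hip} contains the proof of Theorem \ref{thm:hip}. The standard facts that we rely on are listed in the appendix.

\section{Proof of Theorem \ref{thm:origin}}\label{sec:main}

Call a hypersurface in $(\PP^1)^n$ \emph{admissible} if it is irreducible and its equation involves every variable. Equivalently, it is irreducible and any $n-1$ of the coordinates are algebraically independent on it. The closure $S$ of the zero set of $F$ is admissible.

We regard a tuple $f$ as a finite map from $(\PP^1)^n$ to itself. Each component of the hypersurface $f^{-1}(S)$ maps onto $S$, and so is admissible. These components correspond to the irreducible factors of \eqref{eq:subst}, and we also write $\nu(S;f)$ for their number. Their degrees in $t_i$ add up to at most $d\deg f_i$. In particular,
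\begin{equation}\label{eq:trivial}
\nu(S;f)\le d\deg f_1 .
\end{equation}

\subsection{Monodromy}

Let $B_i\subset\PP^1$ be finite sets containing $\infty$, and put $P_i=\PP^1\setminus B_i$. Let $S^\circ$ be the set of smooth points of $S$ that lie in $\prod P_i$. It is a connected complex manifold. Choose a base point $a\in S^\circ$, put $\Pi_i=\pi_1(P_i,a_i)$, and let
\[
\Gamma\subset\Pi_1\times\cdots\times\Pi_n
\]
be the image of $\pi_1(S^\circ,a)$. We identify each $\Pi_i$ with the corresponding subgroup of the product.

\begin{lemma}\label{lem:orbits}
$(a)$ If $B_i$ contains the branch values of $f_i$ for every $i$, then $\nu(S;f)$ is the number of orbits of $\Gamma$ on $\prod f_i^{-1}(a_i)$.\\
$(b)$ For each $j$, the projection of $\Gamma$ to $\prod_{i\ne j}\Pi_i$ has index at most $d$.
\end{lemma}

\begin{proof}
The map $f^{-1}(S^\circ)\to S^\circ$ is a covering with fiber $\prod f_i^{-1}(a_i)$. Its total space is smooth and dense in $f^{-1}(S)$, so its connected components correspond to the irreducible components of $f^{-1}(S)$. This gives $(a)$.

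For $(b)$, a nonempty Zariski open subset of $S^\circ$ is a connected covering, of degree at most $d$, of a Zariski open subset $O\subset\prod_{i\ne j}P_i$. The group $\pi_1(O)$ surjects onto $\prod_{i\ne j}\Pi_i$. Since the index does not depend on the base point, the claim follows.
\end{proof}

\subsection{Loops in a single coordinate}

We now assume that $n\ge3$, and find two kinds of elements in $\Gamma\cap\Pi_i$. Put $J=(d!)^2$.

\begin{lemma}\label{lem:commutators}
Each $\Pi_i$ has a normal subgroup $U_i$ of index at most $J$ with $[U_i,U_i]\subset\Gamma$.
\end{lemma}

\begin{proof}
For $j\ne i$, let $U_{ij}$ be the projection of $\Gamma\cap(\Pi_i\times\Pi_j)$ to $\Pi_i$. This is the intersection of $\Pi_i$ with the group in Lemma \ref{lem:orbits}$(b)$, so it has index at most $d$ in $\Pi_i$. Choose $j,k$ with $i,j,k$ distinct, and let $U_i$ be the intersection of the normal cores of $U_{ij}$ and $U_{ik}$.

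Given $u,v\in U_i$, lift $u$ to $\Gamma\cap(\Pi_i\times\Pi_j)$ and $v$ to $\Gamma\cap(\Pi_i\times\Pi_k)$. The commutator of these lifts has $i$th entry $[u,v]$, and its other entries are trivial.
\end{proof}

Next we define the sets $A_i$. For each $i$, fix an index $j\ne i$ and write $F=F(x_i,x_j,x')$, where $x'$ stands for the remaining variables. Let $R(x_i,x')$ be the resultant of $F$ and $\partial F/\partial x_j$ with respect to $x_j$. It is nonzero, since $F$ is irreducible. Set
\begin{equation}\label{eq:A}
A_i=\{\infty\}\cup\{c\mid R(c,x')\equiv0\}\cup\{c\mid F(c,c',x')\equiv0\text{ for some }c'\in\C\}.
\end{equation}
The second set has at most $(2d-1)d$ elements. To bound the third, expand $F$ as a polynomial in $x'$. Its coefficients lie in $\C[x_i,x_j]$ and have no common factor, because $F$ is irreducible and involves $x'$. One nonzero coefficient and a generic linear combination of all of them are therefore coprime. By B\'ezout's theorem on $\PP^1\times\PP^1$, they have at most $2d^2$ common zeros in $\C^2$. Thus $|A_i|\le4d^2+1$.

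A \emph{meridian} around $c\in B_i$ is an element of $\Pi_i$ that follows some path to a point near $c$, circles $c$ once, and returns along the same path.

\begin{lemma}\label{lem:meridians}
If the base point $a$ is generic, then $\Gamma$ contains every meridian around every point of $B_i\setminus A_i$, for every $i$.
\end{lemma}

\begin{proof}
In the notation above, we require that
\[
R(a_i,a')\ne0,\qquad R(c,a')\ne0,\qquad F(c,c',a')\ne0
\]
for all $c\in B_i\setminus A_i$ and $c'\in B_j\setminus\{\infty\}$. These are finitely many conditions, each given by a nonzero polynomial in at most $n-1$ coordinates. They hold at a generic point of $S$, for all $i$ simultaneously.

Fix $c\in B_i\setminus A_i$. The equation $F(x_i,x_j,a')=0$ defines $x_j$ as a multivalued algebraic function of $x_i$. All its branches are holomorphic near $c$, and their values at $c$ lie in $P_j$. Represent a given meridian by $\delta\ell\delta^{-1}$, with $\ell$ a very small circle around $c$. We may assume that, after its starting point, $\delta$ avoids the finitely many $x_i$ at which $R(x_i,a')=0$ or some branch takes a value in $B_j$.

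Continue the branch with initial value $a_j$ along this loop, keeping $x'=a'$ fixed. The branch is single-valued along $\ell$, so we obtain a closed loop in $S^\circ$. Its $j$th coordinate follows a path, makes a loop inside a small disc contained in $P_j$, and retraces the path. That coordinate is therefore null-homotopic, and the loop maps to the given meridian in $\prod\Pi_k$.
\end{proof}

\begin{corollary}\label{cor:reduce}
Every tuple $f$ has decompositions $f_i=g_i\circ h_i$ with $\nu(S;f)=\nu(S;g)$, such that the branch values of $g_i$ lie in $A_i$, and the monodromy group of $g_i$ has an abelian normal subgroup of index at most $J$.
\end{corollary}

\begin{proof}
Let $B_i$ consist of $A_i$ and the branch values of $f_i$, and take $a$ generic. Let $N_i\subset\Pi_i$ be generated by $[U_i,U_i]$ and all meridians around points of $B_i\setminus A_i$. This subgroup is normal, and $\prod N_i\subset\Gamma$ by Lemmas \ref{lem:commutators} and \ref{lem:meridians}.

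The orbits of $N_i$ on $f_i^{-1}(a_i)$ define a decomposition $f_i=g_i\circ h_i$, in which $g_i^{-1}(a_i)$ is the set of these orbits (Section \ref{app:covers}). Since $N_i$ acts trivially on this set, $g_i$ has the two stated properties. Since $\prod N_i\subset\Gamma$, the orbits of $\Gamma$ on $\prod f_i^{-1}(a_i)$ correspond bijectively to those on $\prod g_i^{-1}(a_i)$. Now apply Lemma \ref{lem:orbits}$(a)$.
\end{proof}

\subsection{Markings}\label{sec:markings}

\begin{definition}\label{def:marking}
A \emph{marking} is a function $w:\PP^1\to\{1,2,\ldots,\infty\}$ whose list of values different from $1$ is either empty or one of
\[
(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).
\]
A rational function is \emph{subordinate} to $w$ if all its ramification indices over each point $c$ divide $w(c)$. Every integer is considered to divide $\infty$.
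\end{definition}

Each marking has an orbifold group $W$, which is trivial for the empty marking. Otherwise $W$ is a discrete group of affine maps of $\C$, with a quotient map $p:\C\to\PP^1$ and a translation subgroup $\Lambda$ of index at most $6$. Section \ref{app:orbifolds} gives the details.

The first of our two propositions is proved in Section \ref{sec:genus}.

\begin{proposition}\label{prop:genus}
Let $g$ be a rational function whose monodromy group has an abelian normal subgroup of index at most $J$. Then $g=b\circ e$, where $\deg b\le60J\cdot85^{J^2}$, the Galois closure of $e$ has genus at most $1$, and $e$ is subordinate to a marking $w$.

If $g$ is a polynomial, then $b$ and $e$ can be chosen to be polynomials, with $w$ empty or $w(\infty)=\infty$.
\end{proposition}

Now let $T$ be any admissible hypersurface, and let $w_1,\ldots,w_n$ be markings, with associated data $W_i,p_i,\Lambda_i$. Form $T^\circ$ using sets $B_i$ that contain the marked points, so that $W_i$ is a quotient of $\Pi_i$. Let $\Delta$ be the image of $\pi_1(T^\circ)$ in $\prod W_i$; it is well defined up to conjugacy. If each $e_i$ is subordinate to $w_i$, then by Lemma \ref{lem:orbits}$(a)$ the number $\nu(T;e)$ counts the orbits of $\Delta$ on a fiber of $e$.

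The second proposition is proved in Section \ref{sec:key}.

\begin{proposition}\label{prop:key}
Suppose that $T$ has degree at most $D$ in each variable. Then at least one of the following holds.\\
$(a)$ The index of $\Delta$ in $\prod W_i$ is at most $432D^3$.\\
$(b)$ All the markings are nonempty, and $(p_1,\ldots,p_n)$ maps some hyperplane
\[
\mathcal H=\{c_1s_1+\cdots+c_ns_n=c_0\},\qquad c_1\cdots c_n\ne0,
\]
into $T$. The groups $c_i\Lambda_i$ are pairwise commensurable, and a conjugate of $\Delta$ preserves $\mathcal H$.
\end{proposition}

We can now prove Theorem \ref{thm:origin}. Corollary \ref{cor:reduce} and Proposition \ref{prop:genus} give decompositions $f_i=b_i\circ e_i\circ h_i$ with properties $(a)$--$(c)$ of the theorem, together with markings $w_i$. It remains to prove the last assertion. Apply Proposition \ref{prop:key} to each component $T$ of $b^{-1}(S)$, with $D=60dJ\cdot85^{J^2}$.

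Suppose that alternative $(b)$ holds for some $T$. Put
\[
r_i(s)=b_i\Big(p_i\big((s+c_0/n)/c_i\big)\Big).
\]
Then $(r_1(s_1),\ldots,r_n(s_n))\in S$ whenever $\sum s_i=0$. The groups $c_i\Lambda_i$ have a common subgroup of finite index. If it has rank one, with generator $\omega$, then every $r_i$ is a rational function of $\exp(2\pi\sqrt{-1}\,s/\omega)$, and we rescale all the variables by the same factor. If it has rank two, then the $r_i$ are elliptic for this lattice, and each inherits a rotation from $W_i$. In both cases $F$ has property $(ii)$.

So if $F$ does not have property $(ii)$, then alternative $(a)$ holds for every $T$. Let $W_i^0$ be the intersection of all subgroups of $W_i$ of index at most $432D^3$. It is normal, and its index is bounded in terms of $D$, because $W_i$ is generated by three elements. For every $T$ we have $\prod W_i^0\subset\Delta$.

The orbits of $W_i^0$ on a fiber of $e_i$ define a decomposition $e_i=e_i'\circ h_i'$, independent of $T$, with $\deg e_i'\le[W_i:W_i^0]$. As in the proof of Corollary \ref{cor:reduce}, we have $\nu(T;e)=\nu(T;e')$. Summing over $T$ gives
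\begin{equation}\label{eq:bounded}
\nu(S;f)=\nu(S;b\circ e)=\nu(S;b\circ e').
\end{equation}
Renaming $b_i\circ e_i'$ as $b_i$, and $h_i'\circ h_i$ as $h_i$, finishes the proof. \qed

\medskip
For $n\ge3$, Theorem \ref{thm:number} follows from \eqref{eq:bounded} and \eqref{eq:trivial}, since we saw in the introduction that $(i)$ and $(ii)$ exclude each other.

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

\subsection{Overview of the proof}

We fix all but two coordinates and lift the resulting curve to a product of two one-dimensional groups. If its loops generate a subgroup of large index, then the curve splits into many translates under an isogeny. Counting intersection points shows that this happens only for cosets of subgroups. If all these curves are cosets, then $T$ is linear in the uniformizing coordinates.

\subsection{Curves in a product of two groups}

\begin{lemma}\label{lem:translates}
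Let $G=(\C/\Lambda)\times(\C/\Lambda')$, where each factor is the multiplicative group or an elliptic curve. Let $Z\subset G$ be an irreducible algebraic curve whose two projections are nonconstant and have degree at most $\delta$. Let $Z^\circ$ be a nonempty smooth Zariski open subset of $Z$. If $Z$ is not a coset of a subgroup, then the image of $\pi_1(Z^\circ)$ in $\Lambda\times\Lambda'$ has index at most $2\delta^2$.
\end{lemma}

\begin{proof}
Since $\Lambda\times\Lambda'$ is a finitely generated abelian group, it suffices to prove $k\le2\delta^2$ for every subgroup $L$ of finite index $k$ that contains the image. The map $\pi:G'=\C^2/L\to G$ is an isogeny of algebraic groups, of degree $k$, and it is a trivial covering over $Z^\circ$. Hence $\pi^{-1}(Z)$ consists of $k$ distinct translates $Z'+\kappa$, $\kappa\in\ker\pi$, of one irreducible curve $Z'$.

The difference set $Z'-Z'$ is Zariski dense in $G'$. Otherwise its closure would be an irreducible curve, equal to $Z'-z$ for every $z\in Z'$. That curve would be a subgroup, and $Z$ would be a coset. Being constructible and dense, $Z'-Z'$ contains a nonempty Zariski open set.

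It follows that, for generic $v\in G'$, each curve $Z'+\kappa$ meets each curve $Z'+\kappa'+v$. Also, for generic $v$, these intersections avoid the singular points of $\pi^{-1}(Z)$ and of $\pi^{-1}(Z)+v$. Different pairs $(\kappa,\kappa')$ therefore give different points, and
\[
k^2\le k\,\big|Z\cap(Z+\pi(v))\big|.
\]
Compactify $G$ to a product of two smooth projective curves. The translations extend to this surface, so the closures of the distinct curves $Z$ and $Z+\pi(v)$ are algebraically equivalent. By the Castelnuovo--Severi inequality (Section \ref{app:curves}), their intersection number is at most $2\delta^2$. Thus $k\le2\delta^2$.
\end{proof}

\subsection{The two cases}

If some $w_j$ is empty, then $W_j$ is trivial, and Lemma \ref{lem:orbits}$(b)$ shows that $\Delta$ has index at most $D$. So assume that all the markings are nonempty, and put $G_i=\C/\Lambda_i$. The function $p_i$ induces a morphism $G_i\to\PP^1$ of degree at most $6$.

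Choose a small piece of $T^\circ$ on which no partial derivative of the equation of $T$ vanishes, and introduce local coordinates $s_i$ by $x_i=p_i(s_i)$. In these coordinates, the piece is a graph
\[
s_n=\varphi(s_1,\ldots,s_{n-1})
\]
over a polydisc, and no partial derivative of $\varphi$ vanishes. Analytic continuation along a loop in $T^\circ$ transforms $(s_1,\ldots,s_n)$ by the corresponding element of $\Delta$.

Take a point of the graph and an index $i<n$, and fix all coordinates other than $s_i$ and $s_n$. The resulting arc lies on an irreducible algebraic curve $Z\subset G_i\times G_n$, which we call a \emph{slice}. Both projections of $Z$ are nonconstant and have degree at most $6D$. A smooth Zariski open subset $Z^\circ$, containing the arc, maps into $T^\circ$. Its loops give elements of $\Delta\cap(\Lambda_i\times\Lambda_n)$.

\paragraph{Case 1: Some slice is not a coset.}
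By Lemma \ref{lem:translates}, $\Delta\cap\Lambda_n$ has index at most $72D^2$ in $\Lambda_n$. So $\Delta\cap W_n$ has index at most $432D^2$ in $W_n$. The projection of $\Delta$ to $\prod_{i<n}W_i$ has index at most $D$, by Lemma \ref{lem:orbits}$(b)$. The index of $\Delta$ is the product of the last two indices, which gives alternative $(a)$.

\paragraph{Case 2: Every slice is a coset.}
Each slice is then the image of a line $s_n=cs_i+c'$. Its two projections have finite degree, so $c\Lambda_i$ is commensurable with $\Lambda_n$. Only countably many $c$ have this property. The continuous function $\partial\varphi/\partial s_i$ thus takes countably many values on a polydisc, and must be constant.

Hence the graph is an open subset of a hyperplane $\mathcal H$, whose coefficients are as required in $(b)$. By analytic continuation, $(p_1,\ldots,p_n)$ maps all of $\mathcal H$ into $T$. The relation $\sum c_is_i=c_0$ persists when the $s_i$ are continued along a loop in $T^\circ$. So every element of $\Delta$ maps an open subset of $\mathcal H$ into $\mathcal H$, and being affine, it preserves $\mathcal H$. This gives alternative $(b)$. \qed

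\section{A decomposition of rational functions}\label{sec:genus}

Here we prove Proposition \ref{prop:genus}. We first split off factors of bounded degree until every nontrivial monodromy element has few fixed points. Then we apply the Riemann--Hurwitz formula as in \cite{GT}.

Let $M$ be the monodromy group of $g$, let $A$ be the given abelian normal subgroup, and let $H$ be a point stabilizer. The chain $H\subset AH\subset M$ defines a decomposition $g=b\circ e$ with $\deg b\le J$. The monodromy group of $e$ is the permutation group induced by $AH$ on $AH/H$. The image $V$ of $A$ in this group is abelian and transitive, hence regular. So the group has the form
\[
V\rtimes H_0\ \text{ acting on }V,\qquad H_0\subset\Aut(V),\qquad |H_0|\le J.
\]

Suppose that some $h\ne1$ in $H_0$ fixes more than $|V|/85$ elements of $V$. Then
\[
V'=\bigcap_{k\in H_0}k\big(\Fix(h)\big)
\]
is an $H_0$-invariant subgroup of index at most $85^J$, on which $h$ acts trivially. The chain $H_0\subset V'\rtimes H_0\subset V\rtimes H_0$ gives $e=b_1\circ e_1$ with $\deg b_1\le85^J$. The monodromy group of $e_1$ is $V'\rtimes H_1$, where $H_1\subset\Aut(V')$ is a proper quotient of $H_0$. Replace $b$ by $b\circ b_1$ and $e$ by $e_1$, and repeat.

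After at most $J$ steps we have $g=b\circ e$ with $\deg b\le J\cdot85^{J^2}$, and no such $h$ exists. Put $m=\deg e$. An element of the monodromy group of $e$ that has a fixed point is conjugate into the point stabilizer. Hence every nontrivial element has at most $m/85$ fixed points.

If $m\le60$, we absorb $e$ into $b$, and take the identity function with the empty marking. Assume that $m>60$. Let $\sigma_1,\ldots,\sigma_k$ be the local monodromies at the branch values of $e$, with orders $o_1,\ldots,o_k\ge2$. By Burnside's lemma, $\sigma_j$ has at most $\big(m+(o_j-1)m/85\big)/o_j$ cycles. The Riemann--Hurwitz formula for $e$ gives
\[
2m-2\ \ge\ \frac{84}{85}\,m\sum_j\Big(1-\frac1{o_j}\Big),
\qquad\text{so}\qquad
\sum_j\Big(1-\frac1{o_j}\Big)<2+\frac1{42}.
\]
By Hurwitz's observation (Section \ref{app:orbifolds}), the sum is at most $2$. The Galois closure of $e$ therefore has genus at most $1$.

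If the genus is $1$, then $(o_1,\ldots,o_k)$ is one of the last four lists in Definition \ref{def:marking}, and we use it as the marking. If the genus is $0$, then the monodromy group is a finite group of M\"obius transformations of order greater than $60$. It is thus cyclic or dihedral, and the list is $(o,o)$ or $(2,2,o)$. We obtain the marking by replacing $o$ with $\infty$.

Finally, if $g$ is a polynomial, we normalize $b$ and $e$ to be polynomials (Section \ref{app:covers}). When $m>60$, the local monodromy of $e$ at $\infty$ has order $m>60$, so the construction gives $w(\infty)=\infty$. \qed

\section{The case of two variables}\label{sec:two}

To complete Theorem \ref{thm:number}, let $n=2$, and let $X$ be the normalization of the curve $S$. The coordinates $x_1,x_2$ are functions of degree at most $d$ on $X$. We write $\gamma(Y)$ for the genus of a curve $Y$.

If $\gamma(X)=0$, then a rational parametrization $(R_1(t),R_2(t))$ gives property $(ii)$, with $r_1=R_1(e^s)$ and $r_2=R_2(e^{-s})$. If $\gamma(X)=1$, then $x_1$ and $x_2$ are elliptic functions on the universal cover $\C$ of $X$. When each of them is invariant under a rotation, $(ii)$ holds with $r_1(s)=x_1(s)$ and $r_2(s)=x_2(-s)$. The next two lemmas show that $(i)$ holds in all remaining cases.

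For a connected finite branched cover $Y\to X$, put
\[
\chi(Y)=\frac{2\gamma(Y)-2}{\deg(Y/X)}.
\]
By the Riemann--Hurwitz formula, $\chi$ does not decrease on passing to a further cover. Fix $f=(f_1,f_2)$, and put $k=\nu(S;f)$.

\begin{lemma}\label{lem:small}
The normalization $Z$ of some component of $f^{-1}(S)$ satisfies $\chi(Z)\le2d^2/k$. Consequently, $k\le d^2$ if $\gamma(X)\ge2$.
\end{lemma}

\begin{proof}
Put $m_i=\deg f_i$. The degrees of the components over $X$ add up to $m_1m_2$, so some $Z$ has degree $z\le m_1m_2/k$. The coordinates $t_1,t_2$ generate the function field of $Z$, and $t_i$ has degree at most $dz/m_i$ on $Z$. Riemann's inequality (Section \ref{app:curves}) gives
\[
\chi(Z)\le\frac{2d^2z}{m_1m_2}\le\frac{2d^2}{k}.
\]
If $\gamma(X)\ge2$, then $\chi(Z)\ge\chi(X)\ge2$, so $k\le d^2$.
\end{proof}

\begin{lemma}\label{lem:elliptic}
If $\gamma(X)=1$ and $k>6d^3\cdot d!$, then each of $x_1,x_2$ is invariant under a rotation.
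\end{lemma}

\begin{proof}
By symmetry it suffices to treat $x=x_1$. Put $t=t_1$, take $Z$ from Lemma \ref{lem:small}, and work in an algebraic closure of its function field. Let $L$ be the function field of $X$, and let $\widetilde L$ be its Galois closure over $\C(x)$, which has degree at most $d!$. By L\"uroth's theorem, $\C(t)\cap\widetilde L=\C(u)$ for some $u$. Write
\[
x=b(u),\qquad u=e(t),\qquad m=\deg e.
\]
Then $\deg b\le d!$, and \eqref{eq:trivial} gives $m\ge k/(d\cdot d!)$.

Let $X'$ and $Y$ be the curves with function fields $L(u)$ and $L(t)$, so that we have a tower $Z\to Y\to X'\to X$. Since $\deg(X'/X)\le d!$ and $\chi(X')\le2d^2/k<2/d!$, the curve $X'$ has genus $1$. It is therefore unramified over $X$. The total ramification of $Y\to X'$ is
\[
\rho=2\gamma(Y)-2\le\frac{2d^2\cdot d!}{k}\,m .
\]
The extension $\widetilde L/\C(u)$ is Galois and meets $\C(t)$ in $\C(u)$, so the two fields are linearly disjoint over $\C(u)$. Hence $Y$ is the normalization of the whole fiber product of $u:X'\to\PP^1$ and $e:\PP^1\to\PP^1$.

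For $c\in\PP^1$, let $w(c)$ be the greatest common divisor of the ramification indices of $u$ over $c$, and put $\Sigma=\sum_c(1-1/w(c))$. Call a point of $e^{-1}(c)$ \emph{bad} if its ramification index $\beta$ does not divide $w(c)$. In that case some point of $u^{-1}(c)$ has an index $\alpha$ not divisible by $\beta$. This pair of points contributes $\beta-\gcd(\alpha,\beta)\ge\beta/2$ to $\rho$ (Section \ref{app:curves}). So the indices of all bad points add up to at most $2\rho$. Every other point of $e^{-1}(c)$ satisfies $\beta-1\le\beta(1-1/w(c))$. The Riemann--Hurwitz formula for $e$ now gives $2m-2\le2\rho+m\Sigma$, and thus
\[
\Sigma\ \ge\ 2-\frac2m-\frac{2\rho}m\ \ge\ 2-\frac{6d^2\cdot d!}{k}\ >\ 2-\frac1d .
\]

Let $\delta\le d$ be the degree of $u$ on $X'$. The Riemann--Hurwitz formula for $u$ gives $\Sigma\le2$, with equality only if every index over every $c$ equals $w(c)$. Each $w(c)$ divides $\delta$, so $\delta\Sigma$ is an integer. Therefore $\Sigma=2$.

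It follows that $w$ is a marking, and that $\C\to X'\to\PP^1$ is its universal orbifold covering. The deck group of this covering contains a rotation, which preserves $u$ and hence $x=b(u)$. Since $X$ and $X'$ have the same universal cover, this proves the lemma.
\end{proof}

\section{Application: Hereditarily irreducible polynomials}\label{sec:hip}

\begin{proof}[Proof of Theorem \ref{thm:hip}]
Suppose that $\nu(S;f)>1$. We must find a reducible substitution of bounded degree, consisting of polynomials if the $f_i$ are polynomials. Take the decompositions $f_i=b_i\circ e_i\circ h_i$ and the markings $w_i$ given by Corollary \ref{cor:reduce} and Proposition \ref{prop:genus}. In the polynomial case we normalize all composition factors to be polynomials.

If $b^{-1}(S)$ is reducible, then $b$ is the required substitution. Otherwise apply Proposition \ref{prop:key} to $T=b^{-1}(S)$. In alternative $(a)$, the argument leading to \eqref{eq:bounded} provides the substitution $b\circ e'$.

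In alternative $(b)$, we may assume that $\Delta$ preserves $\mathcal H$. All the coefficients $c_1,\ldots,c_n$ are nonzero, so each element of $\Delta$ has the same rotation part in all $n$ coordinates. Hence $\Delta_0=\Delta\cap\prod\Lambda_i$ has index at most $6$ in $\Delta$. Also $\Delta_0\cap\Lambda_1=0$. So if $\prod\Lambda_i$ has rank $q$, then $\Delta_0$ has rank at most $q-1$.

Let $e_i^{(7)}$ be the function subordinate to $w_i$ that is described in Section \ref{app:orbifolds}. A fiber of the tuple $e^{(7)}$ is the set $\prod\Lambda_i/7\Lambda_i$, of size $7^q$, on which $\Delta_0$ acts by translations. Each orbit of $\Delta$ thus has size at most $6\cdot7^{q-1}$, and $\nu(S;b\circ e^{(7)})>1$. In the polynomial case we have $w_i(\infty)=\infty$ for all $i$, so the $e_i^{(7)}$ can be taken to be polynomials.
\end{proof}

\begin{corollary}
Fix $n\ge3$ and $d$. Among the polynomials that involve all $n$ variables and have degree at most $d$ in each, the hereditarily irreducible ones form a constructible set. Membership in this set is decidable for polynomials with algebraic coefficients.
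\end{corollary}

\begin{proof}
By Theorem \ref{thm:hip}, hereditary irreducibility is expressed by a computable first-order formula in the coefficients of $F$. Both claims follow from effective quantifier elimination over algebraically closed fields.
\end{proof}

For many polynomials no test is needed.

\begin{corollary}
Let $n\ge3$, and suppose that each set $A_i$ in \eqref{eq:A} equals $\{\infty\}$. Then $\nu(F;f)=1$ for every tuple $f$ of nonconstant rational functions.
\end{corollary}

\begin{proof}
The functions $g_i$ in Corollary \ref{cor:reduce} have at most one branch value, so they have degree $1$.
\end{proof}

For $F=x_1+\cdots+x_n$ this recovers the characteristic-zero result of \cite{Fr87,Sc85}.

\appendix

\section{Tools from the theory of coverings}

\subsection{Coverings and decompositions}\label{app:covers}

The smooth locus of an irreducible complex variety is connected. Removing a proper analytic subset from a connected complex manifold leaves it connected, and the inclusion is surjective on fundamental groups.

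Let $f$ be a rational function with monodromy group $M$ and point stabilizer $H$. A subgroup $K$ with $H\subset K\subset M$ defines an intermediate cover, which has genus zero by L\"uroth's theorem. So $f=g\circ h$, where the fiber of $g$ is $M/K$, and the monodromy group of $h$ is the group induced by $K$ on $K/H$. Taking $K=NH$, with $N$ normal, makes the fiber of $g$ the set of $N$-orbits on the fiber of $f$.

If $f=g\circ h$ is a polynomial, then $g^{-1}(\infty)$ is a single point. Inserting a M\"obius transformation and its inverse therefore makes both $g$ and $h$ polynomials.

\subsection{Euclidean orbifolds}\label{app:orbifolds}

For the following facts see Milnor \cite{Mi1,Mi2}. Let $w$ be a marking. Its orbifold group $W$ is the fundamental group of the complement of the marked points, modulo the $w(c)$th powers of the meridians around the points $c$ with $w(c)<\infty$. The monodromy action of a function subordinate to $w$ factors through $W$.

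If $w$ is nonempty, then its universal orbifold covering is a meromorphic function $p:\C\to\PP^1$. It omits the points with $w(c)=\infty$, and has ramification index exactly $w(c)$ over every other point $c$. Its deck group is $W$, acting by affine maps. We have $W=\Lambda\rtimes\langle\theta\rangle$, where $\Lambda$ is the group of translations, and $\theta$ is the identity or a rotation of order at most $6$.

For $(\infty,\infty)$ and $(2,2,\infty)$ we can take $\Lambda=2\pi\sqrt{-1}\,\Z$, with $p$ a M\"obius transform of $e^s$ and of $\cosh s$, respectively. In the other four cases $\Lambda$ has rank two, $p$ is elliptic, and $\theta\ne1$.

The subgroup $m\Lambda\rtimes\langle\theta\rangle$ defines a cover of genus zero, that is, a rational function $e^{(m)}$ subordinate to $w$, with fiber $\Lambda/m\Lambda$. If $w(\infty)=\infty$, we can take $e^{(m)}$ to be $t^m$ or the $m$th Chebyshev polynomial, followed by an affine map.

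Finally, let $o_j\ge2$ be finitely many integers. Hurwitz observed that if $\sum(1-1/o_j)$ exceeds $2$, then it is at least $2+1/42$. The sum equals $2$ exactly for the last four lists in Definition \ref{def:marking}.

\subsection{Curves}\label{app:curves}

We use three classical facts.

\emph{Riemann's inequality} \cite[Section 3.11]{St}. If the function field of a curve is generated by two nonconstant functions of degrees $\delta_1,\delta_2$, then its genus is at most $(\delta_1-1)(\delta_2-1)$.

\emph{The Castelnuovo--Severi inequality} \cite[Exercise V.1.9]{Ha}. A curve in a product of two smooth projective curves, whose projections have degrees $\delta_1,\delta_2$, has self-intersection number at most $2\delta_1\delta_2$.

\emph{Abhyankar's lemma} \cite[Section 3.9]{St}. Consider two covers of a complex curve, and a point of each, lying over the same point, with ramification indices $\alpha$ and $\beta$. Over this pair, the normalized fiber product has $\gcd(\alpha,\beta)$ points. Each has index $\beta/\gcd(\alpha,\beta)$ over the first cover.

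\end{document}
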